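# Gauss reduction in higher rank: exponential conjugator length in SL(n,ℤ) and other lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every lattice in a simple Lie group of real rank at least two has exactly exponential conjugator length. For n ≥ 3, conjugate matrices in SL(n,ℤ) with entries at most H have a conjugator with entries at most exp(H^C), and this is sharp apart from the exponent. The cocompact case shows that the exponential upper bound for CAT(0) groups is attained. We also prove that deciding conjugacy in SL(3,ℤ) is at least as hard as deciding quadratic residuosity modulo a product of two safe primes.

## 1. Introduction

Gauss reduction joins two conjugate matrices of SL(2,ℤ) by a short chain of small conjugates, and it decides conjugacy in polynomial time. Karpenkov [Ka] extended the description of conjugacy classes to SL(n,ℤ), using reduced Hessenberg matrices and periods of Klein–Voronoi continued fractions. We determine how much of the efficiency of Gauss's theory can survive in any such extension.

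Let Γ be a finitely generated group with word length |·|. Its *conjugator length* CL_Γ(ℓ) is the least L such that any two conjugate elements with |a|+|b| ≤ ℓ have a conjugator of length at most L. We call it *exponential* if c^ℓ ≤ CL_Γ(ℓ) ≤ C^ℓ for all large ℓ, where 1 < c < C. See [BRS] for a survey.

### Previous results

Conjugacy is decidable in SL(n,ℤ), by Grunewald [Gr] and Sarkisyan [Sar], and in all arithmetic groups, by Grunewald and Segal [GS]. Eick, Hofmann and O'Brien [EHO] gave a practical algorithm for GL(n,ℤ) and asked for a practical canonical form. Bley, Hofmann and Johnston [BHJ] reduced the problem to standard problems of algorithmic number theory.

The Grunewald–Segal method gives no estimate for the conjugator. For matrices with irreducible characteristic polynomial, classical regulator estimates give an exponential upper bound. For the analogous equivalence problem for quadratic forms in at least three variables, Li and Margulis [LM] proved a polynomial bound on the entries.

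Sale [Sa] found conjugators of linear length in the ambient Lie group for certain hyperbolic and unipotent elements, and asked what happens inside a higher-rank lattice. He also recorded the question whether the exponential upper bound for CAT(0) groups [BH] is sharp, noting that no superlinear example was known. Bridson and Riley [BR] recently constructed finitely presented groups with exponential conjugator length.

### New results

In Theorems A and B, Γ is an irreducible lattice in a connected semisimple Lie group 𝒢 with finite centre, no compact factors and real rank at least two.

**Theorem A.** *There is a constant C such that any two conjugate elements a, b ∈ Γ of length at most ℓ are joined by a chain a = a₀, a₁, …, a_m = b, in which each step is conjugation by a generator, |a_i| ≤ Cℓ for all i, and m ≤ C^ℓ.*

**Theorem B.** *If some simple factor of 𝒢 has real rank at least two, then CL_Γ is exponential. In particular, this holds for every lattice in a simple Lie group of real rank at least two.*

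These theorems have three immediate consequences.

1. For each n ≥ 3 there are c, C > 0 with the following property. Conjugate matrices of SL(n,ℤ) with entries at most H ≥ 2 have a conjugator with entries at most exp(H^C). For every large H, some such pair has no conjugator with entries at most exp(H^c).
2. The exponential bound for CAT(0) groups is sharp. It is attained by every cocompact lattice in SL(3,ℝ).
3. For fixed n ≥ 3, conjugacy in SL(n,ℤ) is decidable in polynomial space. One guesses the chain one term at a time and applies Savitch's theorem.

A prime p is *safe* if (p−1)/2 is prime.

**Theorem C.** *Let ν be a product of two distinct safe primes greater than 7, and let x be prime to ν. From ν and x alone one can compute, in deterministic polynomial time, two matrices in SL(3,ℤ) with the same irreducible characteristic polynomial that are conjugate if and only if x is a square modulo ν.*

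So under the quadratic residuosity assumption [GM] for these moduli, no canonical form for conjugacy classes of SL(3,ℤ) is computable in polynomial time. The same holds for the set of reduced matrices of [Ka].

For lattices in products of rank-one groups we prove the upper bound in general, but the lower bound only under condition (Z) of §6. We leave the other such lattices, including Hilbert modular groups, open.

The lower bounds all use one mechanism. It is classical that shrinking an order can make its regulator large. We arrange that a small unit survives in the smaller order, while a second unit returns to it only after being raised to a huge power. Section 2 does this explicitly for SL(3,ℤ) and is independent of the rest.

Throughout, c and C denote positive constants that may change from line to line.

## 2. An explicit family in SL(3,ℤ)

We produce units from polynomials with prescribed values, a device going back at least to [ABC].

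**Lemma 2.1.** *Let Q be a monic polynomial whose roots ρ_i are algebraic integers, and let |·| be a non-archimedean absolute value on the algebraic numbers. If |Q(y)| ≥ 1, then |y−ρ_i| = max(1,|y|) for all i.*

*Proof.* This is clear if |y| > 1. Otherwise all the numbers |y−ρ_i| are at most 1, and their product is at least 1. ∎

Let q > 1 be prime to 6. Choose 1 ≤ t ≤ q with 12t ≡ −1 (mod q). Let y be a root of f, and define η and ε, by

$$f(Y)=tY(Y-4)(Y-5)+1,\qquad \eta=\frac{y}{y-4},\qquad \varepsilon=\frac{y(y-5)}{(y-4)^2}.$$

By Lemma 2.1, η and ε are algebraic units. If y were rational, then η = ±1, so y = 2. But f(2) ≠ 0. Thus F = ℚ(y) is a cubic field, and O = ℤ[η,ε] is an order in it.

Since y−4 is invertible in ℤ[y], we have O ⊂ ℤ[y] ≅ ℤ[Y]/(f). Since f(2) = f(6) = 12t+1, the substitutions y ↦ 2 and y ↦ 6 define ring homomorphisms φ₁, φ₂ : O → ℤ/q. They satisfy

$$(\varphi_1,\varphi_2)(\eta)=(-1,3),\qquad (\varphi_1,\varphi_2)(\varepsilon)=(-3/2,\,3/2).$$

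The images of 1 and η span (ℤ/q)², so (φ₁,φ₂) is surjective. The character χ = φ₁/φ₂ of O^× satisfies

$$\chi(\eta)=-1/3,\qquad \chi(\varepsilon)=-1,\qquad \chi(-1)=1.$$

In particular ε ≠ ±1, so ε² generates F.

For u ∈ (ℤ/q)^× put

$$L_u=\{z\in O:\varphi_1(z)=u\varphi_2(z)\}.$$

These lattices are distinct, and each is stable under ε². Let A_u ∈ SL(3,ℤ) be the matrix of ε² in a basis of L_u. The elements η^iε^j with 0 ≤ i, j ≤ 2 span O. Hence Hermite normal forms give these bases in time polynomial in log q, with all numerators and denominators at most q^C. In particular ‖A_u‖ ≤ q^C.

**Proposition 2.2.** *The matrices in GL(3,ℤ) that conjugate A₁ to A_u are the matrices of the maps L₁ → L_u given by multiplication by the units λ ∈ O^× with χ(λ) = u.*

*Proof.* An isomorphism L₁ → L_u that commutes with ε² is multiplication by some λ ∈ F^×. The lattice L_u contains ker(φ₁,φ₂) and an element mapping to the unit (u,1). Hence O·L_u = O for every u. So λL₁ = L_u forces λO = O. Conversely, every unit λ satisfies λL₁ = L_{χ(λ)}. ∎

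Since det(−I) = −1, conjugacy under GL(3,ℤ) and under SL(3,ℤ) coincide.

**The lower bound for SL(n,ℤ).** Take q = 5^j. The number −1/3 is a primitive root modulo 25, hence modulo q. So all the 4q/5 matrices A_u are conjugate to A₁.

Suppose each has a conjugator of norm at most e^R. We obtain 4q/5 distinct units of O, all of whose conjugates are at most q^C e^R in absolute value. Nonzero vectors in the logarithmic unit lattice of a cubic field have length bounded below by an absolute constant, and that lattice has rank at most two. Therefore q ≪ (R + log q)², so R ≫ √q for large q.

For n > 3 use A_u ⊕ I. All conjugators between these matrices are block diagonal.

**Proof of Theorem C.** Put q = 35ν. Choose u ≡ x (mod ν) with u ≡ 1 (mod 35), and output A₁ and A_u.

Define ψ : O^× → {±1}² by the Legendre symbols of χ modulo 5 and modulo 7. Then ψ(η) = (−1,1), ψ(ε) = (1,−1) and ψ(−1) = (1,1). By Dirichlet's unit theorem, O^×/±(O^×)² has order at most four. Hence ker ψ = ±(O^×)².

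If A₁ and A_u are conjugate, then u = χ(λ) for some λ ∈ ker ψ. So u is a square modulo q, and x is a square modulo ν.

Conversely, write ν = (2p′+1)(2p″+1). The squares in (ℤ/ν)^× form a cyclic group of order p′p″. The square χ(η¹²) = 3⁻¹² is not 1 modulo either prime factor of ν, because p′, p″ ≥ 5. So it generates this group. It is also 1 modulo 35. If x is a square, then u is therefore a power of χ(η¹²), and the matrices are conjugate. ∎

## 3. Preliminaries

We use [PlR] for standard facts on algebraic and arithmetic groups.

By Margulis's arithmeticity theorem [Ma], there are a number field k, an adjoint absolutely simple k-group G′, and a homomorphism

$$\pi:\Gamma\to G(\mathbb Q),\qquad G=\operatorname{Res}_{k/\mathbb Q}G',$$

with finite central kernel and arithmetic image Λ. The simple factors of 𝒢 correspond to the archimedean places where G′ is noncompact.

Embed G in SL(𝔤) = SL_N by the adjoint representation, using a basis of a Λ-stable lattice. Fix e ≥ 1 with x^e ∈ Λ for all x ∈ G(ℤ). The group Γ acts on representations of G through π.

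From now on H ≥ 2 is a parameter, and constants are independent of H. A number, vector or matrix is *small* if its norm is at most H^C. A rational one has *small height* if it is small and has a small common denominator. By Lubotzky, Mozes and Raghunathan [LMR], π(γ) is small if and only if |γ| = O(log H).

**Lemma 3.1.** *A fixed real-valued semialgebraic function, defined over the real algebraic numbers, takes small values at rational points of small height.*

*Proof.* By quantifier elimination, its graph is described by the signs of finitely many integer polynomials Q_i(v,T). For a given v, the value is a root of some Q_i(v,T) that is not identically zero in T. Otherwise the fibre of the graph would contain an interval. Clear denominators and apply Cauchy's bound for roots. ∎

We recall reduction theory [Bo, §§12–15]. Fix a minimal parabolic ℚ-subgroup and a maximal ℚ-split torus S in it. Choose a Cartan involution θ that inverts S and is defined over the real algebraic numbers. Let K ⊂ G(ℝ) be its fixed group. There are a finite set Ξ ⊂ G(ℚ) and an open Siegel set 𝔖 = WDK with the following properties.

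- D = {s ∈ S(ℝ)° : β(s) > c₀ for all simple roots β}, where c₀ > 0.
- The elements w, s⁻¹ws and s⁻²ws² stay bounded for w ∈ W and s ∈ D.
- G(ℝ) = ΛΞ𝔖.
- Only finitely many δ ∈ Λ satisfy δΞ𝔖 ∩ Ξ𝔖 ≠ ∅.

**Lemma 3.2.** *Let x = δξσ with δ ∈ Λ, ξ ∈ Ξ and σ ∈ 𝔖. Then σ is small in each of the following cases.*

*(a) Every nonzero vector of x⁻¹ℤ^N has length at least H^{−C}.*

*(b) x⁻¹ax is small for some a ∈ Λ that lies in no proper parabolic ℚ-subgroup.*

*Proof.* Write σ = wsκ. Then s⁻¹σ is bounded, so it suffices to show that β(s) is small for each simple root β.

(a) Fix a nonzero rational vector X of weight β with ξX integral. The vector x⁻¹δξX = σ⁻¹X lies in x⁻¹ℤ^N and has length O(1/β(s)).

(b) The element a′ = (δξ)⁻¹a(δξ) has bounded denominators, and s⁻¹a′s is small. Let P_β be the standard maximal parabolic subgroup attached to β. Let X be a fixed rational generator of the top exterior power of the Lie algebra of its unipotent radical, and let λ be the weight of X.

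The stabilizer of the line through X is P_β, and a′ ∉ P_β. So a′X has a nonzero component of some weight μ, where λ−μ is a sum of simple roots that includes β. This component has bounded denominators, so its norm is ≫ 1. The corresponding component of s⁻¹a′sX therefore has norm ≫ β(s). ∎

## 4. Proof of Theorem A

Let G act on V = End(𝔤)³ by conjugation, and give V(ℝ) the inner product induced by θ. Suppose that v has a closed G(ℝ)-orbit. Let Min(v) be the set of vectors of least norm in that orbit, and put

$$\Omega_v=\{x\in G(\mathbb R):x^{-1}v\in \operatorname{Min}(v)\}.$$

By Richardson and Slodowy [RS], Min(v) is a single K-orbit, and its points have θ-stable stabilizers. The set Ω_v/K is connected, because it is the minimum set of the convex function xK ↦ ‖x⁻¹v‖² on the symmetric space.

The next lemma makes an argument of Borel and Harish-Chandra [BHC, §5] quantitative, uniformly over all closed orbits. Daw and Orr [DO] prove related quantitative versions.

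**Lemma 4.1.** *Suppose that v has small height and closed orbit. If δ ∈ Λ and δΞ𝔖 meets Ω_v, then δ⁻¹v is small.*

*Proof.* After scaling, assume that v is integral. Let x = δξwsκ ∈ Ω_v and put v′ = (δξ)⁻¹v. Then v′ = wsv₁ with v₁ ∈ Min(v). So s⁻¹v′ = (s⁻¹ws)v₁ is small.

The vector v′ has bounded denominators, so its nonzero S-weight components v′_λ have norm ≫ 1. The identity

$$\|s^{-2}v'_\lambda\|=\|s^{-1}v'_\lambda\|^2/\|v'_\lambda\|$$

shows that s⁻²v′ = (s⁻²ws²)s⁻¹v₁ is small. Hence ‖s⁻¹v₁‖ ≤ R for a small integer R.

Define

$$\Phi(v,R)=\sup\{\|\theta(g)v_2\| : v_2\in\operatorname{Min}(v),\ g\in G(\mathbb R),\ \|gv_2\|\le R\}.$$

This is finite. Indeed, we may fix v₂, since Min(v) is one K-orbit. As the orbit is closed, the elements g in question lie in a compact set times Stab(v₂), and θ preserves Stab(v₂).

The function Φ is semialgebraic, so Φ(v,R) is small by Lemma 3.1. Taking g = s⁻¹ shows that sv₁ is small. Hence so is δ⁻¹v = ξwsv₁. ∎

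**Lemma 4.2.** *Let γ ∈ Γ. Suppose that v has closed orbit, and that v and γ⁻¹v have small height. Then there is an edge path 1 = γ₀, …, γ_m = γ in the Cayley graph of Γ with every γ_i⁻¹v small.*

*Proof.* Lemma 3.1, applied to the least norm of an element of Ω_v, gives small elements x₀ ∈ Ω_v and x₁ ∈ Ω_{γ⁻¹v}. By Lemma 3.2(a), x_i ∈ δ_iΞ𝔖 with δ_i ∈ Λ small.

Both x₀ and π(γ)x₁ lie in Ω_v. The open sets δΞ𝔖/K cover the connected set Ω_v/K. So there is a sequence of elements δ, running from δ₀ to π(γ)δ₁, such that each set δΞ𝔖 meets Ω_v and consecutive sets intersect. Consecutive elements differ by an element of a fixed finite set, and each δ⁻¹v is small by Lemma 4.1.

Lift this sequence to Γ and fill it in with paths of bounded length. Join its ends to 1 and to γ by paths of length O(log H), using [LMR]. All the vectors along the resulting path are small. ∎

Now let b = γ⁻¹aγ with |a|, |b| ≤ ℓ, and put H = 2^ℓ. We reduce to the case of a closed orbit.

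Write the Jordan decomposition π(a) = a_s exp(ad X). Complete X to an 𝔰𝔩₂-triple (X,h,Y) in the reductive Lie algebra fixed by a_s. If X = 0, take the zero triple.

These objects can be chosen with small height. The Jordan decomposition takes boundedly many rational operations. The triple is found, as in the Jacobson–Morozov theorem, by solving two linear systems. First solve [[X,Y′],X] = 2X and put h = [X,Y′]. Then solve [X,Y] = h and [h,Y] = −2Y. Set

$$v_a=(a_s,\ \exp(\operatorname{ad}X),\ \exp(\operatorname{ad}Y)).$$

The three entries generate a group with reductive Zariski closure. So v_a has a Zariski-closed orbit [Ri], and hence a closed real orbit [BHC].

Define v_b in the same way, from a triple (X_b,h_b,Y_b) in the Lie algebra 𝔩 fixed by b_s. The vectors γ⁻¹v_a and v_b have the same first two entries. By Kostant's conjugacy theorem [Ko],

$$\gamma^{-1}v_a=u\,v_b\quad\text{for some }u\in\exp(\operatorname{ad}\mathfrak u),\qquad \mathfrak u=\ker(\operatorname{ad}X_b)\cap[X_b,\mathfrak l].$$

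The algebra 𝔲 is positively graded by ad h_b, and its exponential centralizes π(b). Choose a homogeneous basis X₁, …, X_r of small height, in order of increasing degree.

After multiplying the X_i by small integers, we may assume that exp(ad X_i) = π(n_i), where n_i ∈ Γ commutes with b. To see this, first clear denominators and multiply by e. The commutator of a lift with b is then central of bounded order, so a bounded power of the lift commutes with b.

The spans of X_i, …, X_r form a central series of 𝔲. Reducing one coordinate at a time, we can write

$$u=\pi(n)\exp(t_r\operatorname{ad}X_r)\cdots\exp(t_1\operatorname{ad}X_1),\qquad n\in\langle n_1,\dots,n_r\rangle,\quad 0\le t_i<1.$$

Then γn conjugates a to b, and (γn)⁻¹v_a is small. It has the same denominator as v_a.

Lemma 4.2 now gives an edge path (γ_i) from 1 to γn along which a_i = γ_i⁻¹aγ_i has small image. Thus |a_i| ≤ Cℓ. Deleting loops makes the a_i distinct, so at most C^ℓ of them remain. ∎

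## 5. A criterion for long conjugators

A *long pair at scale H* consists of elements a ∈ Λ and η ∈ G(ℚ) with the following properties.

1. The element a is small and semisimple, and the derived group of Z = Z_G(a)° has compact real points.
2. The element η lies in the centre of Z, and its powers η^m (m ∈ ℤ) have a small common denominator.
3. η^m ∉ G(ℤ) for 0 < m ≤ H^c.

**Proposition 5.1.** *If long pairs exist for all large H, with uniform constants, then CL_Γ is exponential.*

*Proof.* Put Δ = (Λ∩Z)⟨η⟩. We first show that, uniformly in H,

$$\#\{z\in\Delta:\log\|z\|\le R\}\ll(1+R)^N.\tag{1}$$

Decompose ℂ^N into weight spaces for the connected centre of Z. By property 1, every z ∈ Z(ℝ) is semisimple, and its eigenvalues on each weight space have a common modulus. The logarithms of these moduli define a homomorphism Log : Δ → ℝ^N.

The group Δ has bounded denominators, so it preserves a lattice. By Kronecker's theorem there is ε_N > 0 such that ‖Log z‖ < ε_N forces z to have finite order. So the points of Log Δ are ε_N-separated. The kernel of Log is a torsion subgroup of a conjugate of GL_N(ℤ), so its order is bounded in terms of N. This proves (1).

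For 0 < m ≤ H^c, Lemma 3.2(a) gives η^m = δ_mσ_m with δ_m ∈ Λ and σ_m small. Hence

$$b_m=\delta_m^{-1}a\delta_m=\sigma_m a\sigma_m^{-1}$$

is a small Λ-conjugate of a.

Suppose that each b_m equals y_m⁻¹ay_m, with y_m ∈ Λ and log‖y_m‖ ≤ R. Then z_m = y_mδ_m⁻¹ centralizes a, and z_mη^m = y_mσ_m.

The number of components of Z_G(a) is at most the order of the Weyl group. So ≫ H^c of the z_m lie in one component. Fix one of them, z_{m₀}. The corresponding elements

$$(y_{m_0}\sigma_{m_0})^{-1}y_m\sigma_m=z_{m_0}^{-1}z_m\,\eta^{m-m_0}$$

lie in Δ, and they are distinct by property 3. Now (1) gives H^c ≪ (R + log H)^N. Thus R ≫ H^{c/N} for large H.

Lifting a and δ_m to Γ, we obtain conjugate elements of length O(log H) all of whose conjugators have length ≫ H^{c/N}. The upper bound is Theorem A. ∎

## 6. Groups with a singular unit

Consider the following condition.

> **(Z)** Some semisimple η₀ ∈ G(ℤ) of infinite order commutes with a connected semisimple ℚ-subgroup whose real points are noncompact.

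**Proposition 6.1.** *If (Z) holds, then long pairs exist for all large H.*

*Proof.* Replace η₀ by a power, so that the Zariski closure T₁ of ⟨η₀⟩ is a torus. Let M = Z_G(T₁). Let M′ ≠ 1 be the product of those ℚ-simple factors of [M,M] that have noncompact real points. Choose a maximal ℚ-torus T of M and a prime p such that T splits over ℚ_p. Put T′ = T∩M′.

*A root.* Some root α of (G,T) is nontrivial on both T₁ and T′. Otherwise the roots of M′ would be orthogonal to all other roots, and M′ would be normal in G. Since G is ℚ-simple, T₁ would then be central, which is impossible. Note that α(η₀) is a p-adic unit of infinite order.

*Approximation in M′.* Let Θ ⊂ M′(ℤ) be the image of a principal congruence subgroup of the simply connected cover of M′. We use three facts.

- Θ is Zariski dense in M′, by Borel density.
- Its p-adic closure Θ_p is open in M′(ℚ_p), and its closures at different primes are independent, by strong approximation.
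- Its reduction modulo q has diameter O(log q) with respect to fixed generators. This follows from property (τ) for congruence subgroups [Cl], applied to each ℚ-simple factor.

By openness, we can fix n ≥ 1 and x_∞ ∈ T′(ℚ_p)∩Θ_p with α(η₀ⁿx_∞) = 1.

Call x ∈ M′ *generic* if it is M′-conjugate to some x′ ∈ T′ such that β(η₀ⁿx′)^e ≠ 1 for every root β that is nontrivial on T₁T′. For generic x ∈ Θ, the element (η₀ⁿx)^e is semisimple. Its connected centralizer is the product of a central torus containing T₁ with the compact ℚ-simple factors of [M,M].

The generic elements contain a nonempty Zariski-open set. Choose an integer polynomial that vanishes on the non-generic elements of M′ but not at some x_* ∈ Θ. Choose a prime r ≠ p that does not divide its value at x_*. Then every x ∈ Θ with x ≡ x_* (mod r) is generic.

*A change of lattice.* Let j = ⌊log_p H⌋, and let u_α be the root homomorphism over ℚ_p. The element

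$$g_j=u_\alpha(p^{-2j})=\alpha^\vee(p)^{-j}\,u_\alpha(1)\,\alpha^\vee(p)^{j}$$

commutes with η₀ⁿx_∞. We claim that g_jG(ℤ_p) contains an element g ∈ G(ℤ[1/p]) of small height.

Let G⁺ be the image of the ℚ_p-points of the simply connected cover of G, and put K⁺ = G⁺∩G(ℤ_p). By strong approximation and compactness, there is a finite set 𝓔 ⊂ G(ℤ[1/p]) with K⁺h ⊂ 𝓔K⁺ for each h ∈ {α^∨(p)^{±1}, u_α(1)}. By induction, g_j ∈ 𝓔^{2j+1}K⁺. This proves the claim.

*The pair.* Choose x ∈ Θ of word length O(j) with

$$x\equiv x_\infty \pmod{p^{Cj}},\qquad x\equiv x_*\pmod r.$$

If C is large enough, then g_j⁻¹η₀ⁿxg_j is p-integral. Hence g⁻¹η₀ⁿxg ∈ G(ℤ). Put

$$a=g^{-1}(\eta_0^nx)^eg,\qquad \eta=g^{-1}\eta_0g.$$

Properties 1 and 2 hold by construction. If η^m ∈ G(ℤ), then

$$g_j^{-1}\eta_0^mg_j=\eta_0^m\,u_\alpha\!\big(p^{-2j}(1-\alpha(\eta_0)^{-m})\big)$$

is p-integral. This gives 2j − C ≤ ord_p(1−α(η₀)^m) ≤ ord_p(m) + C. So m ≫ p^{2j}, which proves property 3. ∎

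## 7. Type A: embedding units

For the rest of the paper, fix an archimedean place v₀ of k where G′ has rank at least two.

In §§7–8 we assume that G′ has type A_{d−1}, so d ≥ 3. Then G′ is the adjoint group of U = {x ∈ B : xx* = 1}. Here B is a central simple algebra of degree d over a quadratic étale k-algebra E, and * is a unitary involution. In the *inner* case, E = k×k and B = B₀×B₀^{op}.

Fix a *-stable O_E-order O_B. Choose a finite set Σ of places of k that contains the archimedean and dyadic places. Take it so large that, for v ∉ Σ, the algebra E is unramified at v and O_{B,v} is the endomorphism ring of a unimodular hermitian lattice. We also require Σ to contain a finite place that splits in E and, if E is a field, a finite place that does not.

An étale k-algebra F of degree d is *admissible* if the following hold for all v ∈ Σ.

- **(A1)** If v is finite and splits in E, then F_v is a field.
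- **(A2)** If v is finite and does not split in E, then F_v has a field factor of odd degree.
- **(A3)** If v is real and splits in E, and B is quaternionic at v, then F_v is a product of copies of ℂ.
- **(A4)** If v is real and U(k_v) = U(p,q), then F_v has at most min(p,q) factors ℂ.

Put F_E = F⊗_kE, with the involution induced from E, and F¹ = {z ∈ F_E : z z̄ = 1}. In the inner case we identify F¹ with F^×. An admissible F is a field, and F_E is a field if E is. So the torus F¹, taken modulo the centre of U, is anisotropic over k.

**Lemma 7.1.** *If F is admissible, then F_E embeds in B compatibly with the involutions. Moreover, there is an integer n₀, independent of F, with the following property. If γ ∈ F¹ is an algebraic unit with F_E = E[γ], then the embedding can be chosen so that*

$$\gamma^{n_0}\in O_B,\qquad F_E\cap O_B[1/n_0]=O_E[1/n_0][\gamma].$$

*Proof.* *Local embeddings.* Conditions (A1)–(A4) give embeddings at the places of Σ. At split places this is the usual criterion for embedding in a central simple algebra. At nonsplit places use the hermitian forms Tr(c x ȳ) on F_{E,v}, with c ∈ F_v^×. Condition (A2) lets us prescribe the determinant, and (A4) lets us prescribe the signature.

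For v ∉ Σ put R = O_{E,v}[γ]. If no γ is given, let R be the maximal order. The ring R is stable under the involution, and its dual is a free R-module of rank one. By étale descent, R = R₀⊗O_{E,v}, where R₀ is the fixed ring. The dual of R₀ is invertible, hence free because R₀ is semilocal. If λ generates it, then λ(x ȳ) is a unimodular hermitian form on R.

All unimodular hermitian lattices of rank d over O_{E,v} are isomorphic. So we get an embedding ι_v with ι_v⁻¹(O_{B,v}) = R.

*A global embedding.* We claim that some global embedding ι is U(k_v)-conjugate to such an ι_v for every v ∉ Σ. In the inner case this follows from the Albert–Brauer–Hasse–Noether and Skolem–Noether theorems.

Suppose that E is a field. Embeddings of fields with involution into algebras with unitary involution satisfy the local-global principle [PrR, Theorem A(i)]. So there is a global embedding ι₀. We may take ι_v = ι₀ for v ∈ Σ and for almost all other v.

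Write ι_v = g_vι₀g_v⁻¹, with g_v = 1 for almost all v. Then g_v^*g_v = ι₀(c_v) with c_v ∈ F_v^×, and N_{F/k}(c_v) = N_{E/k}(Nrd g_v). The quadratic idele class character of F_E/F is that of E/k composed with N_{F/k}. It is therefore trivial on (c_v).

By class field theory, some c ∈ F^× differs from every c_v by a local norm from F_E. Thus ι₀(c) has the form g*g everywhere locally. By Landherr's Hasse principle for hermitian forms, ι₀(c) = g*g for some g ∈ B^×. Then ι = gι₀g⁻¹ proves the claim.

*Integrality.* At a finite v ∈ Σ, the element ι(γ) lies in a compact subgroup of U(k_v). It is therefore conjugate into one of finitely many fixed maximal compact subgroups. Together with the claim, this gives a single finite adele of U that conjugates ι into the desired position at all finite places.

By finiteness of class numbers, after replacing ι by a U(k)-conjugate we may take this adele from a fixed finite set. Then ι⁻¹(O_{B,v}) = O_{E,v}[γ] outside a fixed finite set of places. At each remaining finite place, ι(γ) lies in one of finitely many fixed compact groups, so a fixed power of it is integral. ∎

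We may replace n₀ by any multiple.

**Corollary 7.2.** *If U(k_{v₀}) = GL_m(ℍ) with m ≥ 3, then (Z) holds.*

*Proof.* By weak approximation, choose an extension F₀/k of degree m and a quadratic extension F/F₀ such that F is admissible and F₀⊗k_{v₀} = ℂ×ℝ^{m−2}. Embed F_E in B.

The image of the torus F₀¹ in G′ is anisotropic over k and has rank m−2 ≥ 1 at v₀. By Dirichlet's unit theorem, it contains an integral element of infinite order. Its centralizer in U(k_{v₀}) has a factor GL₂(ℂ), so the derived group of its centralizer is noncompact. ∎

## 8. Type A: constructing the units

Assume now that B is not quaternionic at v₀. Given algebraic integers ρ₁, ρ₁′, ρ₂, ρ₂′, define rational functions

$$u_i(Y)=\frac{Y-\rho_i}{Y-\rho_i'},\qquad \gamma(Y)=\frac{u_1(Y)}{u_2(Y)^2},\qquad \eta(Y)=u_2(Y).$$

**Lemma 8.1.** *One can choose these algebraic integers and a monic P ∈ O_k[Y] of degree d so that:*

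*(i) ρ₁−ρ₁′ = 2(ρ₂−ρ₂′) ≠ 0;*

*(ii) γ(Y) has a double pole at ρ₂, its other poles are simple, and P′(ρ₂) ≠ 0.*

*Moreover, for every sufficiently divisible fixed n₀ and all large H, there is t ∈ k^× of logarithmic height O(log H) such that:*

*(iii) F = k[y] = k[Y]/(P−1/t) is admissible;*

*(iv) u₁(y) and u₂(y) are algebraic units in F¹;*

*(v) the prime-to-n₀ part 𝔱 of the numerator ideal of t has norm at least H^c.*

*Proof.* If E is a field, write E = k(ω) with ω² ∈ O_k, and let ρ_i′ be the conjugate of ρ_i over k. We take n₀ divisible by the finite places of Σ. In each case below, (i) and (ii) can be read off from the formulas.

*Case 1: E = k×k.* Take

$$P=Y(Y-1)\cdots(Y-d+1),\qquad(\rho_1,\rho_1',\rho_2,\rho_2')=(2,0,1,0).$$

*Case 2: E is a field and d ≥ 4.* For a large fixed integer r, take

$$P=\big((Y-r)^2-4\omega^2\big)(Y^2-\omega^2)\prod_{i=1}^{d-4}(Y+ir),\qquad \rho_1=r+2\omega,\quad\rho_2=\omega.$$

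In these two cases we choose t ∈ O_k, so (iv) follows from Lemma 2.1. At each v ∈ Σ∖{v₀}, admissibility holds on a nonempty open set of t, as follows.

- For (A1), take ord_v t = 1. The reversed polynomial of tP−1 is then Eisenstein.
- For (A2), take t near 1/P(y₀), with y₀ ∈ k_v large. Then P−1/t has a simple root in k_v.
- For (A3), d is even. Take t negative and close to zero.
- For (A4), note that r^{−d}P(rY) tends to (Y−1)²Y²∏(Y+i) as r → ∞. Subtracting a small positive constant from this limit gives d simple real roots. So, for large r, the polynomial P−1/t has d simple real roots for an interval of t.

At the other places dividing n₀, require t to be a unit.

By strong approximation, k_{v₀} is dense in the compact group 𝔸_k/k. So the t ∈ O_k that satisfy all these conditions are relatively dense in k_{v₀}. We may therefore choose t of size comparable to H at v₀, and bounded away from 0 and ∞ at the other archimedean places and at the places dividing n₀. This gives (v) and the height bound.

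At v₀ the only possible condition is (A4), with min(p,q) ≥ 2. It holds because P−1/t has at least d−4 real roots when t is large.

*Case 3: E is a field and d = 3.* The place v₀ splits in E, because the rank there is two. So O_E contains a unit τ₀ of infinite order and relative norm one. After passing to a power, we may assume that

$$\operatorname{ord}_w(\tau_0^j-1)=\operatorname{ord}_w(\tau_0-1)+\operatorname{ord}_w(j)\qquad(j\ge1)$$

at all finite places w above Σ.

For r ∈ O_k put ρ₁ = r+2ω, ρ₂ = −2r+ω and ρ₃ = −3ω. Expanding gives

$$\prod_{i=1}^3(Y-\rho_i)=P-\kappa,\qquad\prod_{i=1}^3(Y-\rho_i')=P+\kappa,$$

where

$$P=Y^3+rY^2-(2r^2+7\omega^2)Y-9r\omega^2,\qquad \kappa=6\omega(r^2-\omega^2).$$

For each finite v ∈ Σ that splits in E, fix a place w above v. By taking r suitably close to ω at these places, arrange that

$$\operatorname{ord}_w(2\kappa)\not\equiv\operatorname{ord}_w(\tau_0-1)\pmod 3.\tag{2}$$

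Also take r very large at all real places, and take n₀ divisible by 2κ.

Fix j₀ such that τ₁ = τ₀^{j₀³} satisfies ord_w(τ₁−1) > ord_w(2κ) at all w dividing n₀. For j ≡ 1 (mod n₀) put

$$\tau=\tau_1^{\,j},\qquad t=\frac{1-\tau}{\kappa(1+\tau)}\in k.$$

If P(y) = 1/t, then P(y)+κ = 2κ/(1−τ) and P(y)−κ = 2κτ/(1−τ). Both have absolute value at least one at every finite place. So Lemma 2.1 gives (iv).

At the places in (2), ord_w t is positive and prime to 3. So F_v is a totally ramified cubic field, and (A1) holds. Condition (A2) is automatic, and (A3) does not occur.

Put ε = 1/(2[E:ℚ]). By equidistribution of irrational rotations, we can choose j ≡ 1 (mod n₀), comparable to log H, with |1−τ| ≥ ε at every archimedean place where |τ₀| = 1. These include all places of type (A4). At such a place 1/t = O(r²), while r⁻³P(rY) tends to Y(Y−1)(Y+2) as r → ∞. Since r was chosen large, P−1/t has three real roots. This proves (iii).

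Finally, |N_{E/ℚ}(1−τ)| ≥ H^c, because τ₁ has a conjugate outside the unit circle. The valuations of 1−τ at places dividing n₀ do not depend on j. At every other prime factor of 1−τ, the valuations of t and 1−τ agree. This proves (v). ∎

**Proposition 8.2.** *Long pairs exist for all large H.*

*Proof.* Take n₀ as in Lemmas 7.1 and 8.1, and divisible by d(ρ₂−ρ₂′). At almost every place, an element of U whose adjoint action is integral normalizes the matrix ring O_{B,v}. It is then a central multiple of a unit of that ring. So, after enlarging n₀, we may assume:

(∗) An element of U(k) whose reduced norm is a unit and whose image lies in G(ℤ) belongs to O_B[1/n₀].

Fix a multiple n of n₀ such that the (n/n₀)-th power of every element of U(k)∩O_B has image in Λ.

*Regularity.* We claim that P and γⁿ generate the function field ℂ(Y). Let φ be the covering of smooth projective curves defined by the subfield they generate. By (ii), φ is unramified at ρ₂, so γⁿ has a pole of order 2n at φ(ρ₂). Any other point of that fibre would be a pole of γⁿ of order at least 2n, and there is none. Hence φ has degree one.

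So, for all but finitely many t, the function γⁿ separates the roots of P−1/t. For large H, take t from Lemma 8.1 and write γ = γ(y) and η = η(y). Then F_E = E[γⁿ]. Embed F_E in B by Lemma 7.1, and let a ∈ Λ be the image of γⁿ. It is regular semisimple, and its connected centralizer is a ℚ-anisotropic torus that contains the image of η.

*Property 2.* The unit γⁿ has logarithmic height O(log H), so the norm of its discriminant is small. This integer multiplies the maximal order of F_E into O_E[γⁿ] ⊂ O_B. Hence the images in G(ℚ) of all powers of η have a small common denominator.

*Property 3.* Let 𝔭 divide 𝔱, and extend the 𝔭-adic absolute value to the algebraic numbers. Since 𝔭 does not divide d, two distinct roots y₁, y₂ of P−1/t satisfy

$$|1/y_1|=|1/y_2|=|1/y_1-1/y_2|=|t|^{1/d}.$$

By (i), we have expansions in 1/Y with integral coefficients:

$$\gamma(Y)=1+O(Y^{-2}),\qquad \eta(Y)=1-(\rho_2-\rho_2')Y^{-1}+O(Y^{-2}).$$

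Therefore η(y₁)/η(y₂) = 1+ζ with |ζ| = |t|^{1/d}, while |γ(y₁)−γ(y₂)| ≤ |ζ|².

Suppose that η^m has image in G(ℤ). By (∗) and Lemma 7.1, η^m is a polynomial in γ over O_E[1/n₀]. Hence |(1+ζ)^m−1| ≤ |ζ|², which gives |m| ≤ |ζ|. This holds for every 𝔭 dividing 𝔱, so 𝔱 divides m^d. Property 3 now follows from (v).

*Property 1.* There are finitely many conjugacy classes of real maximal tori, and the eigenvalues of a are small. So x⁻¹ax is small for some x ∈ G(ℝ).

The element a lies in no proper parabolic ℚ-subgroup. Otherwise it would lie in a Levi ℚ-subgroup of one and commute with a nontrivial split torus. By Lemma 3.2(b), some Λ-conjugate of a is small. Conjugating a and the image of η by the same element of Λ preserves properties 2 and 3. ∎

## 9. The remaining types

Condition (Z) is invariant under isogeny and passes from subgroups to larger groups. By Borel density, it holds whenever G′ contains two commuting semisimple k-subgroups that are both noncompact at v₀.

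**Proposition 9.1.** *If G′ is not of type A, then (Z) holds.*

*Proof.* Suppose first that the real form at v₀ is 𝔰𝔭(p,q), so that p, q ≥ 2. Then G′ is isogenous to the group of a hermitian form over a quaternion algebra. Diagonalize the form, and divide the basis into two sets that each span a subspace indefinite at v₀. This gives the two commuting subgroups.

In the other cases, let 𝒴 be the projective homogeneous k-variety of long root subgroups of G′. We use two facts from Tits's tables [Ti], for groups not of type A.

- Over ℝ, the variety 𝒴 has a point unless the real form is compact, 𝔰𝔬(m,1), 𝔰𝔭(p,q), 𝔣₄₍₋₂₀₎ or 𝔢₆₍₋₂₆₎.
- Over a p-adic field, 𝒴 has a point over every quadratic extension. Types B, C, E₇, E₈, F₄ and G₂ split over such an extension. In types D_n and E₆, the vertex adjacent to the extended vertex is distinguished in every p-adic index.

Choose a quadratic field extension L/k that is nonsplit at every v ≠ v₀ where G′ is not quasi-split. Let L split at v₀, unless the form there is 𝔢₆₍₋₂₆₎, in which case let L be complex at v₀.

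Then 𝒴 has points over all completions of L. By Harder's Hasse principle for projective homogeneous varieties [Ha], it has an L-point, and so it is L-rational. Hence the k-points of Res_{L/k}𝒴 are Zariski dense. We may therefore choose a long root subgroup over L that is opposite to its Galois conjugate.

These two root subgroups generate a k-subgroup J₁ of type A₁. Their normalizers are opposite maximal parabolic subgroups. Let J₂ be the derived group of their common Levi subgroup. It is defined over k and commutes with J₁, and J₁J₂ has maximal absolute rank.

If L splits at v₀, then J₁ is split there. The rank of J₂ at v₀ is one less than that of G′. Both groups are then noncompact, and (Z) holds.

In the remaining case, J₂ has type A₅. All maximal tori of 𝔢₆₍₋₂₆₎ have real rank two, so the same is true of J₁J₂. This forces the real form 𝔰𝔲(2) ⊕ 𝔰𝔩₃(ℍ). Corollary 7.2, applied to J₂, gives (Z). ∎

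**Proof of Theorem B.** If G′ is not of type A, or is of type A and quaternionic at v₀, then (Z) holds by Proposition 9.1 or Corollary 7.2. Proposition 6.1 then gives long pairs. In all other cases Proposition 8.2 gives them. Apply Proposition 5.1. ∎
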